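# $C^*$-ALGEBRAS OF PRODUCT SYSTEMS AND THE CUNTZ ALGEBRA $\mathcal O_2$

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Hirshberg showed that the $C^*$-algebra $\mathcal W_E$ of a continuous product system of Hilbert bimodules is $K$-contractible. We determine this algebra up to isomorphism when the coefficient algebra is finite dimensional and $E$ is irreducible with infinite dimensional fibers: it is $\mathcal O_2\otimes\mathcal K$. No unit is assumed. In particular, Arveson's spectral $C^*$-algebra of every nontrivial product system, type III included, is simple, purely infinite and isomorphic to $\mathcal O_2\otimes\mathcal K$. This answers Arveson's question on simplicity. For reducible systems we decide exactly when $\mathcal W_E$ absorbs $\mathcal O_2$.

Arveson ([A2], see also [A3]) attached to each product system $E$ of Hilbert spaces its spectral algebra $C^*(E)$, a continuous time version of the Cuntz algebras. He proved that it is nuclear, and that it is simple if $E$ is nontrivial and has a unit, that is, a nonzero measurable multiplicative section. He left simplicity in general open. For systems with a unit, Zacharias proved $K$-contractibility ([Z1]) and pure infiniteness ([Z2]), so that the Kirchberg–Phillips theorem identifies the algebra. Hirshberg ([H1]) extended the construction to product systems of Hilbert bimodules, and proved that the resulting algebra $\mathcal W_E$ always satisfies $KK(\mathcal W_E,\mathcal W_E)=0$.

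For systems without units (type III, see [I] for examples), the $K$-theory is therefore known. As far as we know, neither simplicity nor pure infiniteness has been established for them; the survey [HZ] describes the earlier work. We prove both, which turns Hirshberg's $KK$-equivalence with $0$ into an isomorphism theorem.

**Theorem 1.** *Let $E$ be an irreducible product system over a finite dimensional $C^*$-algebra, with infinite dimensional fibers. Then*
$$\mathcal W_E\cong\mathcal O_2\otimes\mathcal K .$$
*In particular, $C^*(E)\cong\mathcal O_2\otimes\mathcal K$ for every nontrivial product system of Hilbert spaces.*

Absorption of $\mathcal O_2$ is strictly stronger than $K$-contractibility. Without irreducibility, we can say exactly when it holds.

**Theorem 2.** *Let $E$ be a product system over a finite dimensional $C^*$-algebra $\mathcal A$. Then $\mathcal W_E\cong\mathcal W_E\otimes\mathcal O_2$ if and only if $\dim pE_1p>1$ for every minimal projection $p\in\mathcal A$.*

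Hirshberg's theorem is an ingredient of our proofs. It allows any separable coefficient algebra, whereas we treat only finite dimensional ones (see Remark 16).

**Definition 3.** From now on $\mathcal A$ is a finite dimensional $C^*$-algebra. A *product system* over $\mathcal A$ is a measurable bundle $E=\{E_x\}_{x>0}$ of separable Hilbert $\mathcal A$-bimodules, with an associative multiplication which induces bimodule unitaries $E_x\otimes_{\mathcal A}E_y\to E_{x+y}$. As in Arveson's definition, the multiplication is jointly Borel. We take the fibers to be full, and the left actions to be unital and injective. We call $E$ *irreducible* if $pE_1p'\ne0$ for all nonzero projections $p,p'\in\mathcal A$.

**Definition 4.** Let $\mathcal F=\int^\oplus_{\mathbb R_+}E_x\,dx$. The elements of $\mathcal A$ and of $E$ are regarded as operators on $\mathcal F$, by left multiplication. The algebra $\mathcal W=\mathcal W_E$ is the $C^*$-algebra generated by the operators
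$$W_f=\int_{\mathbb R_+}f(x)\,dx,\qquad f\in L^1(E).$$

Examples:

(1) If $\mathcal A=\mathbb C$, then $E$ is irreducible, and nontrivial means that the fibers are infinite dimensional. Arveson's $C^*(E)$ is the closed span of the operators $W_fW_g^*$, which is all of $\mathcal W_E$ by Corollary 6. Every nonzero representation of $E$ integrates to a representation of $C^*(E)$ ([A3]), and by Theorem 1 this representation is faithful. Thus, for any $E_0$-semigroup of $\mathcal B(H)$ which does not consist of automorphisms, the integrated intertwiners generate a copy of $\mathcal O_2\otimes\mathcal K$.

(2) A stationary continuous time Markov chain on a finite set $\mathcal S$ gives a product system over $C(\mathcal S)$ ([H1], example 3), whose algebra is a continuous version of a Cuntz–Krieger algebra. If the chain is irreducible and has at least two states, then Lemma 7 and Theorem 1 show that this algebra is $\mathcal O_2\otimes\mathcal K$.

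(3) For the trivial system $E_x=\mathbb C$ one obtains the Wiener–Hopf algebra, an extension of $C_0(\mathbb R)$ by $\mathcal K$. It is $K$-contractible, but it is not simple and does not absorb $\mathcal O_2$.

## Proof of simplicity and pure infiniteness

The argument has three steps. First, $E$ has a section $u$ which is almost multiplicative at short times, and this is enough to produce a nonzero projection $q\in\mathcal W$. Next, by averaging over frequencies, we find a weakly null sequence in a short fiber whose terms correlate with their translates at some frequency $\theta$. As in Cuntz's treatment of $\mathcal O_\infty$ ([C]), such a sequence compresses a given element to a scalar. We have no control over $\theta$, so the compression takes place under a gauge translate $\gamma_\theta(q)$. Finally, $\gamma_\theta(q)$ is homotopic to $q$, so the value of $\theta$ does not matter.

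We first fix notation. Inner products are linear in the second variable. If $e\in E_x$ and $e'\in E_y$, then $e^*e'=\langle e,e'\rangle$ when $x=y$, and $e^*e'\in E_{y-x}$ when $x<y$. Since $\mathcal A$ is finite dimensional, $\mathcal F$ consists of the sections with $\|\xi\|_2^2=\int\|\xi(x)\|^2dx<\infty$, and $\|\cdot\|_2$ is equivalent to the module norm. If $p\in\mathcal A$ is a minimal projection, then $E_xp$ and $\mathcal Fp$ are Hilbert spaces, with scalar product given by $\langle\xi,\eta\rangle=(\xi|\eta)p$.

The *gauge action* is $\gamma_\theta=\operatorname{Ad}U_\theta$, where $(U_\theta\xi)(x)=e^{i\theta x}\xi(x)$. It multiplies $E_x$ by $e^{i\theta x}$, and it is point-norm continuous on $\mathcal W$.

Let $\mathcal D$ be the space of bounded measurable sections with bounded support. For $f,g\in\mathcal D$ define elements of $\mathcal D$ by
$$(fg)(x)=\int_0^xf(y)g(x-y)\,dy,\qquad (f\star g)(x)=\int_0^\infty f(y)^*g(x+y)\,dy .$$
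Then $f\star g=W_f^*g$, and
$$W_fW_g=W_{fg},\qquad W_f^*W_g=W_{f\star g}+W_{g\star f}^* .\tag{1}$$
It follows that $\mathcal W_0=\operatorname{span}\{W_fW_g^*\mid f,g\in\mathcal D\}$ is a $*$-algebra.

The following continuity statement is essentially known for Hilbert spaces (compare [L]). We prove it in the appendix. Here $\xi u_s$ denotes the section $x\mapsto\xi(x-s)u_s$, taken to be $0$ for $x\le s$.

**Lemma 5.** *Let $p\in\mathcal A$ be a minimal projection. There is a measurable section $u$ of unit vectors $u_s\in pE_sp$, $s>0$, such that as $s,t\to0$:*

1. $\|u_s\eta-\eta\|_2\to0$ *for $\eta\in p\mathcal F$, and* $\|\xi u_s-\xi\|_2\to0$ *for $\xi\in\mathcal Fp$;*
2. $\|u_su_t-u_{s+t}\|\to0$;
3. $\|(\xi\star\xi')(s)-(\xi|\xi')u_s\|\to0$ *for $\xi,\xi'\in\mathcal Dp$;*
4. $\|u_sT-pT\|\to0$ *for $T\in\mathcal W$.*

Write $1\in\mathcal A$ as a sum of minimal projections, and let $\mathbf u_s$ be the sum of the corresponding sections. Then $\mathbf u_s\to1$ strongly on $\mathcal F$, and $\|\mathbf u_sT-T\|\to0$ for $T\in\mathcal W$.

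**Corollary 6.** *$\mathcal W_0$ is dense in $\mathcal W$, the elements of $\mathcal A$ and $E$ are multipliers of $\mathcal W$, and $\mathcal W$ is not unital.*

*Proof.* Let $g_\delta=\delta^{-1}\chi_{(0,\delta]}\mathbf u$. Then $W_{g_\delta}W_f^*\to W_f^*$ as $\delta\to0$, so $W_f\in\overline{\mathcal W_0}$ for $f\in\mathcal D$. This gives density.

If $e\in E$ or $e\in\mathcal A$, then $eW_f=W_{ef}$, and $e^*W_f$ has the form $W_{f'}+W_{f''}^*$. Hence $e\mathcal W_0$ and $e^*\mathcal W_0$ lie in $\mathcal W$.

Since $W_{g_\delta}\to1$ strongly, a unit of $\mathcal W$ would be the identity operator, and then $\mathbf u_s\to1$ in norm. But $\mathbf u_s^*$ annihilates the sections supported in $(0,s)$. $\square$

Choose one minimal projection $p_i$ in each simple summand of $\mathcal A$, $1\le i\le n$, and put $N_{ij}(x)=\dim p_iE_xp_j$. These matrices satisfy $N(x+y)=N(x)N(y)$, with the convention $0\cdot\infty=0$.

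**Lemma 7.** *The relation $N_{ij}(x)\neq0$ does not depend on $x$, and it is a preorder. If $C$ is one of its equivalence classes, then either $N_{ij}(x)=\infty$ for all $i,j\in C$ and all $x$, or $C=\{i\}$ and $N_{ii}(x)=1$ for all $x$.*

*Proof.* By Lemma 5 the diagonal entries are nonzero, so all entries are nondecreasing in $x$. Suppose $N_{ij}(x)\ne0$ and $y>0$. Choose $m$ with $nx/m\le y$. The graph of $N(x/m)$ contains a path from $i$ to $j$, and hence one with at most $n$ edges. So $N_{ij}(y)\ne0$. Reflexivity and transitivity are now clear.

A path between two points of $C$ stays in $C$, so the restrictions of the matrices $N(x)$ to $C$ are also multiplicative. If $|C|\ge2$, this gives $N_{ij}(x)\ge2^{m-1}$ for all $m$ and all $i,j\in C$. If $C=\{i\}$, then $N_{ii}(x)=N_{ii}(x/m)^m$ for all $m$, so $N_{ii}(x)$ is $1$ or $\infty$. By monotonicity and multiplicativity, the value is independent of $x$. $\square$

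When $u$ is a unit, the next lemma amounts to the familiar fact that the Cayley transform of the shift semigroup is a proper isometry. Approximate multiplicativity turns out to be enough.

**Lemma 8.** *For every minimal projection $p\in\mathcal A$ there is a projection $q_p\in p\mathcal Wp$ which is nonzero on $\mathcal Fp$.*

*Proof.* Let $h_t(x)=te^{-tx}$, $B_t=W_{h_tu}$ and $V_t=p-2B_t$. The quantity
$$\|u_y^*u_{x+y}-u_x\|\le\|u_{x+y}-u_yu_x\|\tag{2}$$
is at most $2$, and tends to $0$ as $x,y\to0$. We also have $\int_0^\infty h_t(y)h_t(x+y)\,dy=h_t(x)/2$. Splitting the double integral for $B_t^*B_t$ along the diagonal, we get
$$\big\|B_t^*B_t-\tfrac12(B_t+B_t^*)\big\|\le2\iint h_t(y)h_t(x+y)\,\|u_y^*u_{x+y}-u_x\|\,dx\,dy .$$
After rescaling $x$ and $y$ by $t$, dominated convergence shows that this tends to $0$ as $t\to\infty$. Hence $\|V_t^*V_t-p\|\to0$.

Now consider the unit vector $\eta_t(x)=\sqrt{2t}\,e^{-tx}u_x$ in $p\mathcal Fp$. We have
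$$(V_t^*\eta_t)(x)=\sqrt{2t}\,e^{-tx}\int_0^\infty2te^{-2ty}\,(u_x-u_y^*u_{x+y})\,dy .$$
By (2) and the same rescaling, $\|V_t^*\eta_t\|\to0$.

Fix $t$ with $\|V_t^*V_t-p\|<\frac12$ and $\|V_t^*\eta_t\|<\frac12$, and set $S=V_t(V_t^*V_t)^{-1/2}\in p+p\mathcal Wp$. Then $S^*S=p$, so $q_p=p-SS^*$ is a projection in $p\mathcal Wp$. Since $\|S^*\eta_t\|<1$, we have $q_p\eta_t\ne0$. $\square$

From here through Corollary 14, we fix a minimal projection $p$ such that $pE_xp$ is infinite dimensional for all $x$, and a section $u$ as in Lemma 5.

**Definition 9.** For $a>0$, $v\in pE_ap$ and $\theta\in\mathbb R$, let
$$\kappa(v,\theta)=2\operatorname{Re}\int_0^ae^{i\theta s}\,(vu_s|u_sv)\,ds .$$

Note that $|\kappa(v,\theta)|\le2a\|v\|^2$.

**Lemma 10.** *For every sufficiently small $a>0$ there are unit vectors $v_n\in pE_ap$ and real numbers $\theta_n$ such that $v_n\to0$ weakly and $\kappa(v_n,\theta_n)\ge a/4$.*

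*Proof.* Let $a$ be so small that $\|u_su_t-u_{s+t}\|\le\frac1{20}$ whenever $s+t\le a$, and put $L=a/2$. For a unit vector $m\in pE_Lp$, define $F:\mathbb R\to pE_ap$ by
$$F(x)=u_x\,m\,u_{L-x}\qquad(0<x<L),$$
and $F(x)=0$ elsewhere. Let $\hat F(\theta)=\int e^{i\theta x}F(x)\,dx$.

For $0<s<x<L$, the unit vectors
$$F(x)u_s=u_x\,m\,u_{L-x}u_s\qquad\text{and}\qquad u_sF(x-s)=u_su_{x-s}\,m\,u_{L-x+s}$$
are at distance at most $\frac1{10}$, whatever $m$ is. So Plancherel's theorem gives, for each $s>0$,
$$\frac1{2\pi}\operatorname{Re}\int e^{i\theta s}\big(\hat F(\theta)u_s\,\big|\,u_s\hat F(\theta)\big)\,d\theta=\operatorname{Re}\int\big(F(x)u_s\,\big|\,u_sF(x-s)\big)\,dx\ge\frac9{10}(L-s)_+ .$$
The integrand on the left is bounded by the integrable function $\|\hat F(\theta)\|^2$. We may therefore integrate over $s\in(0,a)$ and apply Fubini's theorem. Together with Plancherel's theorem for $F$ itself, this gives
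$$\frac1{2\pi}\int\kappa(\hat F(\theta),\theta)\,d\theta\ge\frac9{10}L^2,\qquad\frac1{2\pi}\int\frac a4\|\hat F(\theta)\|^2\,d\theta=\frac12L^2 .\tag{3}$$

Let $P_n$ be finite rank projections on $pE_ap$ increasing to the identity, and fix $n$. For each $x\in(0,L)$ the map $m\mapsto F(x)$ is a linear isometry. So if $m$ runs through an orthonormal sequence, dominated convergence gives
$$\frac1{2\pi}\int\|P_n\hat F(\theta)\|^2\,d\theta=\int_0^L\|P_nF(x)\|^2\,dx\longrightarrow0 .$$
By (3), we can choose $m$ so that the function
$$\theta\longmapsto\kappa(\hat F(\theta),\theta)-\frac a4\|\hat F(\theta)\|^2-n\|P_n\hat F(\theta)\|^2$$
has positive integral. Let $\theta_n$ be a point at which it is positive. Then $\hat F(\theta_n)\ne0$, and $v_n=\hat F(\theta_n)/\|\hat F(\theta_n)\|$ satisfies
$$2a\ge\kappa(v_n,\theta_n)>\frac a4+n\|P_nv_n\|^2 .$$
In particular $\|P_nv_n\|\to0$, so $v_n\to0$ weakly. $\square$

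**Claim 11.** *If $v_n\in pE_ap$ are unit vectors tending weakly to $0$, and $f\in\mathcal D$, then*
$$\limsup_n\|v_n^*W_f\|\le\int_0^a\|f(s)\|\,ds .$$

*Proof.* For $e\in E_a$ we have $\langle v_n,e\rangle\to0$ in norm, because $\mathcal A$ is finite dimensional. For $s>a$, the products $ee'$ with $e\in E_a$, $e'\in E_{s-a}$ are total in $E_s$, and $v_n^*ee'=\langle v_n,e\rangle e'$. Hence $\|v_n^*f(s)\|\to0$ for each $s>a$. Now use $\|v_n^*W_f\|\le\int\|v_n^*f(s)\|\,ds$ and dominated convergence. $\square$

Let $\xi\in\mathcal Dp$ be a unit vector, and write $\omega(T)=(\xi|T\xi)$.

**Claim 12.** *For every $c\in\mathbb C1+\mathcal W_0$ there are $k,k'\in\mathcal D$ and $R\in\mathcal W_0$ such that*
$$W_\xi^*cW_\xi=W_k+W_{k'}^*+R,$$
*and such that $\|k(s)-\omega(c)u_s\|\to0$ and $\|k'(s)-\overline{\omega(c)}u_s\|\to0$ as $s\to0$.*

*Proof.* For $c=1$, take $k=k'=\xi\star\xi$ and $R=0$, and use (1) and Lemma 5(3). By linearity it remains to treat $c=W_fW_g^*$. Put
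$$\xi_1=W_f^*\xi,\qquad\xi_2=W_g^*\xi,\qquad f_1=\xi\star f,\qquad g_1=\xi\star g .$$
Then $\xi_1,\xi_2\in\mathcal Dp$ and $(\xi_1|\xi_2)=\omega(c)$. By (1),
$$W_\xi^*cW_\xi=(W_{f_1}+W_{\xi_1}^*)(W_{\xi_2}+W_{g_1}^*).$$
Expanding, we obtain the required form with
$$k=\xi_1\star\xi_2+f_1\xi_2,\qquad k'=\xi_2\star\xi_1+g_1\xi_1,\qquad R=W_{f_1}W_{g_1}^* .$$
The convolutions $f_1\xi_2$ and $g_1\xi_1$ have norm $O(s)$ at $s$, and Lemma 5(3) applies to the other two terms. $\square$

**Lemma 13.** *Let $b\in\mathcal W$, $X\in p\mathcal W$ and $\epsilon>0$. There are $\theta\in\mathbb R$ and $d\in\mathcal W$ such that*
$$\|d^*bd-\omega(b)\,\gamma_\theta(X^*X)\|<\epsilon .$$

*Proof.* We may assume $\|X\|\le1$. For small $a$, take $v_n,\theta_n$ from Lemma 10, and set
$$\kappa_n=\kappa(v_n,\theta_n),\qquad T_n=\int_0^av_n^*u_sv_n\,ds,\qquad Y_n=\gamma_{-\theta_n}(X),\qquad d_n=\kappa_n^{-1/2}\,W_\xi v_nY_n .$$

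Let $c\in\mathbb C1+\mathcal W_0$. Take $k$, $k'$ and $R=\sum_jW_{f_j}W_{g_j}^*$ as in Claim 12; these do not depend on $a$. Apply Claim 11 to the sections $k-\omega(c)\chi_{(0,a]}u$, $\;k'-\overline{\omega(c)}\chi_{(0,a]}u$, $\;f_j$ and $g_j$. We get
$$\limsup_n\big\|v_n^*W_\xi^*cW_\xi v_n-\omega(c)(T_n+T_n^*)\big\|\le r_c(a),\tag{4}$$
where
$$r_c(a)=\int_0^a\Big(\|k(s)-\omega(c)u_s\|+\|k'(s)-\overline{\omega(c)}u_s\|\Big)ds+a^2\sum_j\|f_j\|_\infty\|g_j\|_\infty .$$
By Claim 12, $r_c(a)/a\to0$ as $a\to0$.

Next let $\rho(a)=\sup_{0<s\le a}\|u_sX-X\|$, which tends to $0$ by Lemma 5(4). Applying $\gamma_{-\theta_n}$, we find
$$\|e^{-i\theta_ns}u_sY_n-Y_n\|\le\rho(a)\qquad(0<s\le a).$$
This bound is independent of $\theta_n$. The vector $v_n^*u_sv_n\in pE_sp$ has norm at most $1$, and $u_s^*v_n^*u_sv_n=(v_nu_s|u_sv_n)p$. Replacing $Y_n^*$ by $e^{i\theta_ns}Y_n^*u_s^*$ therefore gives
$$\big\|Y_n^*v_n^*u_sv_nY_n-e^{i\theta_ns}(v_nu_s|u_sv_n)\,Y_n^*Y_n\big\|\le\rho(a).$$
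Integrating over $s$ and adding the adjoint, we have
$$\|Y_n^*(T_n+T_n^*)Y_n-\kappa_nY_n^*Y_n\|\le2a\rho(a).\tag{5}$$
Since $\kappa_n\ge a/4$, (4) and (5) yield
$$\limsup_n\|d_n^*cd_n-\omega(c)Y_n^*Y_n\|\le\frac{4r_c(a)}a+8|\omega(c)|\rho(a),\tag{6}$$
and the right side tends to $0$ with $a$.

Choose $c\in\mathcal W_0$ with $\|b-c\|<\epsilon/4$. Using (6) for $c$ and for $1$, choose first $a$ and then $n$ so that
$$\|d_n^*cd_n-\omega(c)Y_n^*Y_n\|<\epsilon/4,\qquad\|d_n^*d_n-Y_n^*Y_n\|<1 .$$
Then $\|d_n\|^2<2$, and the lemma holds with $d=d_n$ and $\theta=-\theta_n$. $\square$

**Corollary 14.** *Let $b\in\mathcal W$ be positive and nonzero on $\mathcal Fp$.*

1. *$\overline{b\mathcal Wb}$ contains a projection equivalent to $q_p$.*
2. *Every closed gauge invariant ideal which contains $b$ contains $p\mathcal W$.*

*Proof.* Choose the unit vector $\xi\in\mathcal Dp$ so that $\omega(b)>0$, and rescale $b$ so that $\omega(b)=1$.

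(1) Lemma 13 with $X=q_p$ gives $d$ and a projection $q'=\gamma_\theta(q_p)$ with $\|d^*bd-q'\|<1$. Then $g=q'd^*bdq'$ is invertible in $q'\mathcal Wq'$. The element $w=b^{1/2}dq'g^{-1/2}$ satisfies $w^*w=q'$ and $ww^*\in\overline{b\mathcal Wb}$. The gauge action joins $q'$ to $q_p$ by a norm continuous path of projections, so they are equivalent.

(2) For $X\in p\mathcal W$, Lemma 13 approximates $X^*X$ by elements $\gamma_{-\theta}(d^*bd)$ of the ideal. So $X^*X$, and hence $X$, belongs to it. $\square$

**Lemma 15.** *Under the hypotheses of Theorem 1, $\mathcal W$ is simple and purely infinite.*

*Proof.* By Lemma 7, $pE_xp$ is infinite dimensional for every minimal $p$ and every $x$. So Corollary 14 is available for every $p$. Also, a nonzero operator in $\mathcal W$ is nonzero on $\mathcal Fp$ for some minimal $p$.

Let $I$ be a nonzero closed ideal. By Corollary 14(1), $I$ contains some $q_p$. Let $I_0\subseteq I$ be the closed ideal generated by $q_p$. It is gauge invariant, since each $\gamma_\theta(q_p)$ is equivalent to $q_p$. As $q_p$ is nonzero on $\mathcal Fp$, Corollary 14(2) gives $p\mathcal W\subseteq I_0$. If $p'$ is any minimal projection, irreducibility provides $e\in pE_1p'$ with $e^*e=p'$. Then
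$$p'\mathcal W=e^*e\mathcal W\subseteq e^*I_0\subseteq I_0 .$$
Summing over a decomposition of $1$, we get $I_0=\mathcal W$. So $\mathcal W$ is simple.

Now fix $p$ and write $q=q_p$. The representation of $\mathcal W$ on $\mathcal Fp$ is nonzero, hence faithful. By Corollary 14(1), every nonzero hereditary subalgebra contains a projection equivalent to $q$. It remains to see that $q$ is infinite.

If $q\mathcal Wq=\mathbb Cq$, then $\mathcal W$ is Morita equivalent to $\mathbb C$ and $K_0(\mathcal W)=\mathbb Z$, contrary to Hirshberg's theorem. So $q\mathcal Wq$ contains two nonzero orthogonal positive elements. The hereditary subalgebra generated by each of them contains a projection equivalent to $q$. Thus $q$ is infinite. $\square$

## Proof of Theorems 1 and 2

*Proof of Theorem 1.* The algebra $\mathcal W$ is separable. It is simple and purely infinite by Lemma 15, nonunital by Corollary 6, and nuclear by Lemma A.1 of the appendix. By Zhang's dichotomy, a separable nonunital purely infinite simple $C^*$-algebra is stable ([R], Proposition 4.1.3).

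The Kirchberg–Phillips theorem ([Ph]; [R], Theorem 8.4.1) states that two stable, separable, nuclear, simple, purely infinite $C^*$-algebras are isomorphic if they are $KK$-equivalent. We have $KK(\mathcal W,\mathcal W)=0$ by [H1], and $KK(\mathcal O_2,\mathcal O_2)=0$. So the zero class is a $KK$-equivalence between $\mathcal W$ and $\mathcal O_2\otimes\mathcal K$. $\square$

For Theorem 2 we use two further results.

- For separable $C^*$-algebras, absorption of $\mathcal O_2$ passes to hereditary subalgebras, quotients and extensions, and is invariant under stable isomorphism ([TW], sections 3 and 4).
- Let $\psi$ be a representation of a product system $E$ on a Hilbert space $H$. This means that $\psi$ is multiplicative and weakly measurable, restricts to a Toeplitz representation of each fiber, and that $\bigcup_x\psi(E_x)H$ is dense in $\psi(\mathcal A)H$. Then $W_f\mapsto\int\psi(f(x))\,dx$ extends to a representation of $\mathcal W_E$ ([H2]).

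*Proof of Theorem 2.* We use induction on the number of classes in Lemma 7.

Suppose there is one class. If all $N_{ij}$ are infinite, then $\mathcal W$ absorbs $\mathcal O_2$ by Theorem 1, since $\mathcal O_2\otimes\mathcal O_2\cong\mathcal O_2$. Otherwise $\mathcal A$ is a matrix algebra and $pEp$ is a product system of one dimensional Hilbert spaces, which is trivial by [A1]. Inserting matrix units, we see that $p\mathcal Wp$ is the closed span of the $W_fW_g^*$ with $f,g\in p\mathcal Dp$. It acts on $p\mathcal F$, a multiple of $p\mathcal Fp$, so it is the Wiener–Hopf algebra. This has the quotient $C_0(\mathbb R)$, so $\mathcal W$ does not absorb $\mathcal O_2$.

Suppose there are several classes. Choose a class $C$ with $N_{ij}=0$ for $i\in C$, $j\notin C$. Let $z\in\mathcal A$ be the corresponding central projection, and let $z'=1-z$. Then $zEz'=0$. Hence $E^C=zEz$ and $E'=z'Ez'$ are product systems over $z\mathcal A$ and $z'\mathcal A$, each with fewer classes.

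Let $J$ be the closed ideal of $\mathcal W$ generated by $z\mathcal W$. Its full corner $z\mathcal Wz$ is the closed span of the operators $W_{zf}W_{zg}^*$, acting on the Fock module $z\mathcal F$ of $E^C$. So $z\mathcal Wz\cong\mathcal W_{E^C}$ by Corollary 6, and $J$ is stably isomorphic to $\mathcal W_{E^C}$ by [B].

The Fock module of $E'$ is $\mathcal Fz'$. Restriction to it gives a surjection
$$\pi:\mathcal W\to\mathcal W_{E'},\qquad \pi(W_f)=W_{z'fz'},$$
which vanishes on $J$. In the other direction, make $\mathcal F$ a Hilbert space using a faithful trace on $\mathcal A$. Left multiplication is a representation of $E'$ on $\mathcal F$, the density condition following from Lemma 5(1). By [H2] it gives a homomorphism $\sigma:\mathcal W_{E'}\to\mathcal W$ with $\sigma(W_f)=W_f$.

We have $\pi\sigma=\mathrm{id}$, and $W_f-\sigma\pi(W_f)=zW_f+z'W_fz\in J$. So $\sigma\pi$ is the identity modulo $J$, and $\ker\pi=J$. The resulting exact sequence
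$$0\to J\to\mathcal W_E\to\mathcal W_{E'}\to0$$
shows that $\mathcal W_E$ absorbs $\mathcal O_2$ exactly when both $\mathcal W_{E^C}$ and $\mathcal W_{E'}$ do. The induction hypothesis finishes the proof. $\square$

**Remark 16.** One can ask whether Theorem 1 extends to simple, unital, separable, nuclear $\mathcal A$, for continuous product systems whose fibers are not finitely generated. We have not settled this. The main obstacle is in Lemma 10: the function with positive integral becomes $\mathcal A$-valued, and need not be positive at any single frequency.

## Appendix: continuity and nuclearity

We supply here the two technical facts used above. For product systems of Hilbert spaces we claim no novelty for them, nor for Corollary 6; in that case Lemma A.1 is due to Arveson ([A2]).

*Proof of Lemma 5.* Note that $\|ee'\|=\|e\|\,\|e'\|$ for $e\in E_xp$ and $e'\in pE_y$. For $\xi\in\mathcal Fp$ and $\eta\in p\mathcal F$, let
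$$\Delta_s(\xi,\eta)^2=\int_0^\infty\!\!\int_0^\infty\|\xi(x+s)\eta(y)-\xi(x)\eta(y+s)\|^2\,dx\,dy .$$
Define $G(x,l)=\xi(x)\eta(l-x)\in E_l$ for $0<x<l$, and $G=0$ elsewhere. Then $G$ is square integrable. With $l=x+y+s$, the integrand above is $\|G(x+s,l)-G(x,l)\|^2$. Translation is continuous in $L^2(\mathbb R;E_l)$ for each $l$, so dominated convergence gives $\Delta_s(\xi,\eta)\to0$ as $s\to0$.

Fix a unit vector $\xi_0\in\mathcal Dp$, and put $\tilde u_s=(\xi_0\star\xi_0)(s)\in pE_sp$. Then
$$\tilde u_s\eta(y)-\eta(y+s)=\int_0^\infty\xi_0(x)^*\big(\xi_0(x+s)\eta(y)-\xi_0(x)\eta(y+s)\big)\,dx .$$
By the Cauchy–Schwarz inequality,
$$\|\tilde u_s\eta-\eta\|_2^2\le\Delta_s(\xi_0,\eta)^2+\int_0^s\|\eta(y)\|^2\,dy\longrightarrow0 .$$
Taking $\eta\neq0$, we see that $\|\tilde u_s\|\to1$. Choose $s_0$ such that $\tilde u_s\neq0$ for $s\le s_0$. Set $u_s=\tilde u_s/\|\tilde u_s\|$ for $s\le s_0$, and $u_s=(u_{s/n})^n$ for $(n-1)s_0<s\le ns_0$. The first half of (1) follows.

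For the rest, fix $\eta\in p\mathcal F$ with $\|\eta\|_2=1$. The identity
$$\big(\xi(x+s)-\xi(x)u_s\big)\eta(y)=\big(\xi(x+s)\eta(y)-\xi(x)\eta(y+s)\big)+\xi(x)\big(\eta(y+s)-u_s\eta(y)\big)$$
gives
$$\Big(\int_0^\infty\|\xi(x+s)-\xi(x)u_s\|^2dx\Big)^{1/2}\le\Delta_s(\xi,\eta)+\|\xi\|_2\,\|u_s\eta-\eta\|_2\longrightarrow0,$$
which proves the second half of (1).

Part (2) follows from
$$\|u_su_t-u_{s+t}\|=\|u_su_t\eta-u_{s+t}\eta\|_2\le\|u_t\eta-\eta\|_2+\|u_s\eta-\eta\|_2+\|u_{s+t}\eta-\eta\|_2 .$$
Part (3) follows from (1) and
$$(\xi\star\xi')(s)-(\xi|\xi')u_s=\int_0^\infty\xi(x)^*\big(\xi'(x+s)-\xi'(x)u_s\big)\,dx .$$

For (4), the operators $T$ with $\|(u_s-p)T\|\to0$ form a closed right ideal of $\mathcal B(\mathcal F)$. So it suffices to consider $W_f$ and $W_f^*$ with $f\in\mathcal D$. Since $f$ has bounded support, (1) gives
$$\|(u_s-p)W_f\|\le\|u_spf-pf\|_1\to0,\qquad\|W_f(u_s-p)\|\le\|fpu_s-fp\|_1\to0 .$$
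Finally,
$$\|(u_s-p)W_f^*\|^2=\|W_f(2p-u_s-u_s^*)W_f^*\|\le2\|W_f\|\,\|W_f(u_s-p)\|\to0 .\qquad\square$$

**Lemma A.1.** *$\mathcal W$ is nuclear.*

*Proof.* Let $\mathcal T_n\subseteq\mathcal M(\mathcal W)$ be the $C^*$-algebra generated by $\mathcal A$ and $E_{2^{-n}}$. It is a quotient of Pimsner's Toeplitz algebra of $E_{2^{-n}}$ ([P]), which is nuclear because $\mathcal A$ is ([K], Theorem 7.2). The algebras $\mathcal T_n$ increase, so the closure $\mathcal T$ of their union is nuclear. It contains $E_x$ for every dyadic $x$.

Let $\pi$ be the universal representation of $\mathcal W$, extended to $\mathcal M(\mathcal W)$. Then $\pi(\mathcal T)\subseteq\pi(\mathcal W)''$. Conversely, let $e\in E_x$. By Lemma 5(4), $\pi(e\mathbf u_s)\to\pi(e)$ strongly as $s\to0$. Taking $s$ such that $x+s$ is dyadic, we get $\pi(e)\in\pi(\mathcal T)''$.

For $f,g\in\mathcal D$, the integral $W_fW_g=\int W_{f(x)g}\,dx$ converges in norm as a Bochner integral. The ranges of the operators $\pi(W_g)$ are total, by Corollary 6. Hence $\pi(W_f)=\int\pi(f(x))\,dx$ weakly, and so $\pi(W_f)\in\pi(\mathcal T)''$.

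Thus $\mathcal W^{**}=\pi(\mathcal T)''$. A $C^*$-algebra is nuclear if and only if all of its representations generate injective von Neumann algebras ([CE]). Applying this first to $\mathcal T$ and then to $\mathcal W$ proves the lemma. $\square$

## References

[A1] Arveson, W.B., Continuous analogues of Fock space, *Mem. Amer. Math. Soc.* **80** (1989), no. 409.

[A2] Arveson, W.B., Continuous analogues of Fock space. II. The spectral $C^*$-algebra, *J. Funct. Anal.* **90** (1990), 138–205.

[A3] Arveson, W.B., *Noncommutative Dynamics and E-semigroups*, Springer Monographs in Mathematics, Springer-Verlag, 2003.

[B] Brown, L.G., Stable isomorphism of hereditary subalgebras of $C^*$-algebras, *Pacific J. Math.* **71** (1977), 335–348.

[C] Cuntz, J., Simple $C^*$-algebras generated by isometries, *Comm. Math. Phys.* **57** (1977), 173–185.

[CE] Choi, M.-D. and Effros, E.G., Nuclear $C^*$-algebras and injectivity: the general case, *Indiana Univ. Math. J.* **26** (1977), 443–446.

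[H1] Hirshberg, I., $C^*$-algebras of Hilbert module product systems, *J. Reine Angew. Math.* **570** (2004), 131–142; arXiv:math/0205238.

[H2] Hirshberg, I., On the universal property of Pimsner–Toeplitz $C^*$-algebras and their continuous analogues, *J. Funct. Anal.* **219** (2005), 21–33; arXiv:math/0310407.

[HZ] Hirshberg, I. and Zacharias, J., On the structure of spectral algebras and their generalizations, *Advances in quantum dynamics (South Hadley, MA, 2002)*, 149–162, Contemp. Math. **335**, Amer. Math. Soc., 2003.

[I] Izumi, M., $E_0$-semigroups: around and beyond Arveson's work, *J. Operator Theory* **68** (2012), 335–363; arXiv:1209.5838.

[K] Katsura, T., On $C^*$-algebras associated with $C^*$-correspondences, *J. Funct. Anal.* **217** (2004), 366–401.

[L] Liebscher, V., Random sets and invariants for (type II) continuous tensor product systems of Hilbert spaces, *Mem. Amer. Math. Soc.* **199** (2009), no. 930.

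[P] Pimsner, M.V., A class of $C^*$-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$, *Free probability theory (Waterloo, ON, 1995)*, 189–212, Fields Inst. Commun. **12**, Amer. Math. Soc., 1997.

[Ph] Phillips, N.C., A classification theorem for nuclear purely infinite simple $C^*$-algebras, *Doc. Math.* **5** (2000), 49–114.

[R] Rørdam, M., *Classification of Nuclear, Simple $C^*$-algebras*, in Encyclopaedia Math. Sci. **126**, Springer-Verlag, 2002.

[TW] Toms, A.S. and Winter, W., Strongly self-absorbing $C^*$-algebras, *Trans. Amer. Math. Soc.* **359** (2007), 3999–4029.

[Z1] Zacharias, J., Continuous tensor products and Arveson's spectral $C^*$-algebras, *Mem. Amer. Math. Soc.* **143** (2000), no. 680.

[Z2] Zacharias, J., Pure infiniteness of spectral algebras, *J. Funct. Anal.* **178** (2000).
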